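\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Xcal}{\mathcal{X}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{questions}[theorem]{Questions}

\begin{document}
\title[Fine Selmer groups at non-split primes]{Vanishing of $\mu$ for anticyclotomic fine Selmer groups at non-split primes}
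\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime which is inert or ramified in an imaginary quadratic field $K$. We prove that the fine Selmer group over the anticyclotomic $\Z_p$-extension of $K$ is finite for every two-dimensional mod $p$ representation of $G_\Q$ which has cyclotomic determinant and is absolutely irreducible over $K$. There is no condition on the representation at $p$. For elliptic curves with such $p$-torsion which satisfy the Heegner hypothesis away from $p$, this gives the anticyclotomic form of Conjecture A of Coates and Sujatha, whatever the reduction at $p$. We reduce the problem to the non-vanishing modulo $p$ of toric periods on a definite quaternion algebra which is allowed to ramify at $p$. The non-vanishing comes from the Zariski density of certain formal curves through supersingular points.
\end{abstract}
\maketitle
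\tableofcontents

\section{Introduction}
A basic expectation of Iwasawa theory is that everywhere locally trivial cohomology classes modulo $p$ are scarce in a $\Z_p$-extension. For class groups of abelian fields in the cyclotomic tower, this is the theorem of Ferrero and Washington \cite{FW}. For elliptic curves in the same tower, it is Conjecture A of Coates and Sujatha \cite{CS}. In this article we consider the anticyclotomic tower of an imaginary quadratic field. The usual approach goes through a $p$-adic $L$-function and therefore needs control of the Galois representation at $p$. We work only with automorphic forms modulo $p$, and at non-split primes this removes all local hypotheses at $p$.

\subsection{Vanishing of $\mu$ for fine Selmer groups}
Let $K$ be an imaginary quadratic field, $K_\infty=\bigcup_nK_n$ its anticyclotomic $\Z_p$-extension, and $\Gamma=\Gal(K_\infty/K)$. Let $S$ be a finite set of rational primes containing $p$. For a $\Z_p$-extension $L/K$ and a discrete $p$-primary $G_{K,S}$-module $A$, the \emph{fine Selmer group} is
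\[
R_S(L,A)=\ker\Big(H^1(G_{L,S},A)\to\prod_{w\mid S}H^1(L_w,A)\Big).
\]

\begin{questions}
Let $A=E[p^\infty]$ for an elliptic curve $E/\Q$, or more generally let $A$ come from a two-dimensional $p$-adic representation. Is $H^2(G_{L,S},A)=0$ (the weak Leopoldt conjecture)? Is the Pontryagin dual of $R_S(L,A)$ finitely generated over $\Z_p$, that is, torsion with $\mu=0$ (Conjecture A)?
\end{questions}

The following results are known.
\begin{enumerate}
\item For the cyclotomic extension of $\Q$, He and Yan \cite{HY} prove the vanishing of analytic $\mu$-invariants for $p=2,3$. Geng and Zhai \cite{GZ} prove Conjecture A for a given $E$ and all but finitely many $p$.
\item For $L=K_\infty$ and root number $+1$, one can bound a full Selmer group by combining Vatsal's theorem \cite{Vat} with the method of Bertolini and Darmon \cite{BD05}. See \cite{PW}, and \cite{BBL} for inert supersingular primes. These works assume good or multiplicative reduction at $p$.
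\item For $L=K_\infty$ under the Heegner hypothesis, the full Selmer group is not cotorsion. Bertolini \cite{Ber} proved the weak Leopoldt conjecture in many cases of good reduction. Matar \cite{Mat} formulated Conjecture A in this setting and, under additional assumptions, proved it equivalent to a statement about Heegner points modulo $p$ in the completions above $p$. For split $p$, such statements are approached through Serre--Tate expansions, as in the work of Hsieh \cite{Hsi} and Burungale \cite{Bur}. These expansions are not available when $p$ is not split.
\end{enumerate}

Fix a finite field $\F$ of characteristic $p$ and a two-dimensional continuous representation $V$ of $G_\Q$ over $\F$, unramified outside $S$. We consider the following conditions.
\begin{enumerate}
\item[(C1)] The prime $p$ is odd and does not split in $K$.
\item[(C2)] The determinant of $V$ is the cyclotomic character, and $V|_{G_K}$ is absolutely irreducible.
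\item[(C3)] We have $H^0(K_v,V)=0$ for every $v\in S\setminus\{p\}$ which does not split in $K$.
\end{enumerate}

\begin{theorem}\label{main}
Assume \textup{(C1)} and \textup{(C2)}.
\begin{enumerate}
\item The group $R_S(K_\infty,V)$ is finite.
\item Assume also \textup{(C3)}. Let $\Ocal$ be the ring of integers of a finite extension of $\Q_p$ with residue field $\F$. Let $\mathbf T$ be any continuous representation of $G_{K,S}$ on $\Ocal^2$ lifting $V$, and put $A=\mathbf T\otimes\Q_p/\Z_p$. Then $H^2(G_{L,S},A)=0$ and the dual of $R_S(L,A)$ is finitely generated over $\Z_p$, both for $L=K_\infty$ and for all but finitely many other $\Z_p$-extensions $L/K$.
\end{enumerate}
\end{theorem}

The lift $\mathbf T$ may come from a newform of any even weight and any level at $p$. It need not even be geometric. For elliptic curves we obtain the following.

\begin{corollary}\label{elliptic}
Assume \textup{(C1)}. Let $E/\Q$ be an elliptic curve, with arbitrary reduction at $p$, such that $E[p]$ is absolutely irreducible over $K$. Suppose that each prime $v\ne p$ of bad reduction either splits in $K$ or satisfies $E(K_v)[p]=0$. Then Conjecture A and the weak Leopoldt conjecture hold for $E$ over $K_\infty$.
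\end{corollary}

We now describe the proof. Let $D$ be a definite quaternion algebra containing $K$. A mod $p$ automorphic form $\phi$ on $D^\times/\Q^\times$ with the Hecke eigenvalues of $V$ has a toric period $\Theta_\phi$, which is a locally constant function on $\Gamma$ (Definition \ref{period}). We fix the level away from $p$ and let the level at $p$ be arbitrary. There are two steps.

First, CM points on a Shimura curve give cohomology classes whose ramification at an auxiliary prime is $\Theta_\phi$. This construction goes back to \cite{BD05}. We pair these classes only with classes that are locally trivial at $p$, so their behaviour at $p$ does not matter. Global duality then shows that, if $R_S(K_\infty,V)$ is infinite, a single open subgroup of $\Gamma$ fixes every $\Theta_\phi$.

Second, we show that no such subgroup exists when $D$ is suitably chosen (Theorem \ref{nonvanishing}). Local root numbers prescribe $D$ away from $p$. We let $D$ be split or ramified at $p$, whichever is needed for $D$ to exist. Under the Heegner hypothesis it is ramified.

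\subsection{Toric orbits of formal curves}
If $D$ splits at $p$, the second step follows from a theorem of Cornut and Vatsal \cite{CV}, which rests on Ratner's theorems on $p$-adic unipotent flows \cite{Rat}. If $D$ ramifies at $p$, then $D_p^\times/\Q_p^\times$ is compact and has no unipotent flows.

In that case we start with a mod $p$ modular form on a modular or Shimura curve $Y$. Serre \cite{Ser} observed that its values at supersingular points define a form on $D^\times$. We use all of its Taylor coefficients at these points. They give forms of deeper and deeper level at $p$, with the same Hecke eigenvalues. The substitute for the theorem of Cornut and Vatsal is Theorem \ref{density}: a supersingular formal disc, mapped to $Y^m$ by $m$ torus elements whose $p$-components are distinct modulo $K^\times\Q_p^\times$, is Zariski dense in a component. Its proof adapts to supersingular points the monodromy method which Chai \cite{Chai} and Hida \cite{Hida} developed on the ordinary locus.

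\begin{remark}\rm
We do not treat split primes, $p=2$, or $V$ that is not absolutely irreducible over $K$. We also cannot exclude that the cyclotomic extension is one of the finitely many exceptions in Theorem \ref{main}(2). Condition (C3) appears because the non-split primes other than $p$ split completely in $K_\infty/K$.
\end{remark}

\subsection*{Outline}
Automorphic forms modulo $p$ and their toric periods are defined in \S\ref{forms}. The cohomology classes are constructed in \S\ref{classes}, and in \S\ref{selmer} they are paired with the fine Selmer group. In \S\ref{periods} we prove the non-vanishing of toric periods and deduce Theorem \ref{main}. Appendix \ref{appendix} contains the density theorem and does not use the other results of the article.

\subsection*{Notations}
Conditions (C1) and (C2) are assumed throughout.
\begin{enumerate}
\item We write $k=\overline{\F}_p$ and $V_k=V\otimes_\F k$. For a prime $r\notin S$, the trace of an arithmetic Frobenius on $V$ is $a_r$. The determinant gives a pairing $\langle-,-\rangle$ which identifies $V$ with $V^*(1)$.
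\item For a field $L\subset\overline\Q$, the Galois group of its maximal extension unramified outside $S$ is $G_{L,S}$.
\item The ring of finite ad\`eles of $\Q$ is $\A_f$. A superscript $v$ means that the component at $v$ is omitted. We write $\Nrd$ for the reduced norm.
\end{enumerate}

\section{Automorphic forms}\label{forms}
\subsection{The groups $G$ and $T$}
Let $D$ be a definite quaternion algebra over $\Q$ containing $K$. Consider the algebraic groups $G=D^\times/\Q^\times$ and $T=K^\times/\Q^\times\subset G$, and let $D^1$ be the group of elements of reduced norm one. Fix a maximal order $\Ocal_D\supset\Ocal_K$.

\begin{definition}
Let $U^p=\prod_{v\ne p}U_v$ be a compact open subgroup of $G(\A_f^p)$. The pair $(D,U^p)$ is \textbf{admissible} if:
\begin{enumerate}
\item for $v\notin S$, the algebra $D$ splits at $v$ and $U_v$ is the image of $(\Ocal_D\otimes\Z_v)^\times$;
\item for $v\in S\setminus\{p\}$, the group $U_v$ contains the maximal compact subgroup of $T(\Q_v)$.
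\end{enumerate}
\end{definition}

Fix an admissible pair. By the Hasse--Schilling theorem, $\Nrd$ induces a bijection
\[
G(\Q)\backslash G(\A_f)/D^1(\A_f)\simeq\Q_{>0}\backslash\A_f^\times/(\A_f^\times)^2.
\]
The norms from $K$, together with $\Q_{>0}$, generate a subgroup of index two in $\A_f^\times$. By (C1), this subgroup does not contain $\Q_p^\times$. Therefore
\begin{equation}\label{onto}
T(\A_f)G(\Q_p)\longrightarrow\Q_{>0}\backslash\A_f^\times/(\A_f^\times)^2\quad\text{is surjective.}
\end{equation}

\subsection{Automorphic forms modulo $p$}
An \emph{automorphic form} is a locally constant function $\phi\colon G(\Q)\backslash G(\A_f)\to k$. The group $G(\A_f)$ acts on these by right translation. We call $\phi$ a \emph{$V$-eigenform} if $T_r\phi=a_r\phi$ for almost all primes $r$, where $T_r$ is the Hecke operator of degree $r+1$. We put
\[
\Acal_V(U^p)=\{\phi\text{ fixed by }U^p\mid T_r\phi=a_r\phi\text{ for all }r\notin S\}.
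\]
This space is stable under $G(\Q_p)$.

Let $S'$ be the set of primes outside $S$ that ramify in $K$. For $v\in S'$ let $\varpi_v\in T(\Q_v)$ be the image of a uniformizer of $K_v$. We write
\[
\phi^\natural=\prod_{v\in S'}(1+\varpi_v)\,\phi .
\]

\begin{lemma}\label{noneis}
\begin{enumerate}
\item For every $M\ge1$ there are infinitely many primes $r\equiv1\pmod M$ with $a_r\ne r+1$.
\item If $D$ splits at $v$, then no non-zero $V$-eigenform is fixed by $D^1(\Q_v)$.
\item The map $\phi\mapsto\phi^\natural$ is injective on $\Acal_V(U^p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume $p\mid M$. If the claim fails, every element of $G_{\Q(\mu_M)}$ has trace $2$ and determinant $1$ on $V$. This normal subgroup then has a non-zero fixed vector, so it acts trivially. Thus $V$ has abelian image, contrary to (C2).

(2) By strong approximation, such a form $\phi$ is fixed by $D^1(\A_f)$. It then factors through a finite quotient of $\Q_{>0}\backslash\A_f^\times$. Hence $T_r\phi=(r+1)\phi$ for all $r\equiv1$ modulo some $M$, contrary to (1).

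(3) Let $v\in S'$, and let $\phi$ be a $V$-eigenform fixed by $U_v$ with $(1+\varpi_v)\phi=0$. Then $\phi$ is also fixed by $\varpi_vU_v\varpi_v^{-1}$. These two groups are the stabilizers of adjacent vertices of the tree of $G(\Q_v)$, so the group they generate contains the image of $D^1(\Q_v)$. By (2), $\phi=0$. Now apply this to the primes of $S'$ one at a time.
\end{proof}

\subsection{Toric periods}
Put $T^0=T(\A_f^p)\cap U^p$ and $\Gcal=T(\Q)\backslash T(\A_f)/T^0$. Let $\Gcal_0$ be the torsion subgroup of $\Gcal$, which is finite. Class field theory identifies $\Gcal$ with the Galois group of an abelian extension of $K$, and $\Gcal/\Gcal_0$ with $\Gamma$.

\begin{definition}\label{period}
The \textbf{toric period} of $\phi\in\Acal_V(U^p)$ is the function
\[
\Theta_\phi\colon\Gamma\to k,\qquad\Theta_\phi(t)=\sum_{\sigma\in\Gcal_0}\phi(t\sigma).
\]
Elements $t_1,\dots,t_m\in T(\A_f)$ are called \textbf{independent} if their $p$-components have distinct images in $T(\Q_p)/T(\Q)$.
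\end{definition}

\begin{lemma}\label{sum}
There are independent $t_1,\dots,t_m\in T(\A_f)$, with $m\ge1$, such that
\[
\Theta_\phi(t)=\sum_{i=1}^m\phi^\natural(tt_i)\qquad\text{for all }\phi\in\Acal_V(U^p),\ t\in T(\A_f).
\]
\end{lemma}
\begin{proof}
The map $T(\A_f^p)/T^0\to\Gcal$ is injective, because $T(\Q)\to T(\Q_p)$ is. The torsion subgroup $\Gcal_1$ of its source is $(\Z/2)^{S'}$, generated by the $\varpi_v$. Let $t_1,\dots,t_m$ represent $\Gcal_0/\Gcal_1$. The formula is then clear. If the $p$-component of $t_i/t_j$ lies in $T(\Q)$, the class of $t_i/t_j$ in $\Gcal$ comes from $T(\A_f^p)$. It is torsion, so it lies in $\Gcal_1$, and $i=j$.
\end{proof}

\section{Cohomology classes}\label{classes}
In this section we fix a prime $q\notin S$ which is inert in $K$, an embedding $\overline\Q\subset\overline\Q_q$, and a Frobenius element $\Phi\in G_{\Q_q}$. We assume:
\begin{enumerate}
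\item[(A)] The eigenvalues of $\Phi$ on $V$ are $1$ and $-1$.
\end{enumerate}
Thus $q\equiv-1\pmod p$ and $a_q=0$. The prime $q$ of $K$ splits completely in $K_\infty$, and $G_{K_q}$ acts trivially on $V$. Let $\sigma_q$ be an element of the inertia group which generates its maximal pro-$p$ quotient. It determines an identification $\mu_p\simeq\F_p$.

\subsection{The Shimura curve}
Let $U=U^pU_p$, where $U_p\subset G(\Q_p)$ is a torsion-free compact open subgroup. Let $B$ be the indefinite quaternion algebra obtained from $D$ by changing the invariants at $q$ and $\infty$. Let $X/\Q$ be the Shimura curve for $B^\times/\Q^\times$ whose level is $U^q$ away from $q$ and is the image of the units of the maximal order at $q$. It is smooth and projective, and may be geometrically disconnected. Put $J=\mathrm{Pic}^0(X)$.

We use the following facts. For (X1) see \cite{Car}. Fact (X2) is the theorem of \v Cerednik and Drinfeld \cite{BC}. Fact (X3) combines it with Shimura's reciprocity law, as in \cite[\S5]{BD98}.
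\begin{enumerate}
\item[(X1)] The abelian variety $J$ has good reduction outside $S\cup\{q\}$. The operators $T_r$ for $r\notin S\cup\{q\}$ and the Atkin--Lehner involution $w$ at $q$ commute and are defined over $\Q$. We have $\mathrm{Frob}_r^2-T_r\mathrm{Frob}_r+r=0$ on $J[p]$. For some $M$, the $T_r$ with $r\equiv1\pmod M$ preserve every geometric component of $X$.
\item[(X2)] Let $\widehat{\mathcal H}$ be Drinfeld's formal upper half plane. Over the ring of integers of $K_q$, the curve $X$ has the regular semistable model
\[
G(\Q)\backslash\big(\widehat{\mathcal H}\times\Z/2\times G(\A_f^q)/U^q\big),
\]
where $\delta\in G(\Q)$ acts on $\Z/2$ by adding $\ord_q\Nrd\delta$. This description is compatible with the $T_r$. Both $w$ and $\Phi$ act on the dual graph $\mathfrak G$ of the geometric special fibre by adding $1$ in $\Z/2$.
\item[(X3)] For one of the two fixed points $z$ of $T(\Q_q)$ in the upper half plane, the points $x_t=(z,0,t^q)$, with $t\in\Gcal$, are algebraic. The group $G_K$ acts on them through $\Gcal$, by $s\cdot x_t=x_{st}$. The point $z$ reduces to a smooth point of the component indexed by the vertex fixed by $U_q$.
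\end{enumerate}

Put $\mathcal S=G(\Q)\backslash G(\A_f)/U$. The map $(g_qU_q,i,g^q)\mapsto(g_qg^q,\,i-\ord_q\Nrd g_q)$ identifies the set of vertices of $\mathfrak G$ with $\mathcal S\times\Z/2$. The neighbours of $(g,i)$ are the $(g',i+1)$, where $g'$ runs over the $q+1$ terms of $T_q(g)$. The point $x_t$ reduces to the component $(t,0)$.

By (X2), $J$ has purely toric reduction at $q$, with character group $\Xcal=H_1(\mathfrak G,\Z)$. We recall two standard consequences (see \cite[\S\S11--12]{SGA} and \cite[\S2]{Rib}). First, there is an exact sequence, compatible with $G_{\Q_q}$, with $w$ and with the $T_r$,
\begin{equation}\label{toric}
0\to\Hom(\Xcal,\mu_p)\to J[p]\to\Xcal/p\Xcal\to0 .
\end{equation}
Second, let $y$ be a divisor supported on $X(K_q)$, of degree zero on each geometric component. Let $\bar y$ be the $0$-chain on $\mathfrak G$ recording the components to which its points reduce. Write $\bar y=\partial b$ for a $1$-chain $b$. Then the Kummer class of $y$ is represented on the inertia group by a cocycle with
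\begin{equation}\label{kummer}
\sigma_q\longmapsto\pm(b,-)\in\Hom(\Xcal,\mu_p).
\end{equation}
Here $(-,-)$ is the pairing on $1$-chains for which the edges are orthonormal, and the sign does not depend on $y$.

\subsection{Ramification of the classes}

\begin{proposition}\label{class}
Assume \textup{(A)} and let $e\in V$ be an eigenvector of $\Phi$. For every $\phi\in\Acal_V(U^p)$ there are an integer $n$ and a class $\xi\in H^1(K_n,V_k)$, unramified outside $S\cup\{q\}$, such that
\[
(\gamma\xi)(\sigma_q)=\Theta_\phi(\gamma)\,e\qquad\text{for all }\gamma\in\Gamma.
\]
\end{proposition}
\begin{proof}
Choose $U_p$ small enough to fix $\phi$. Define $\varepsilon=\pm1$ by $\Phi e=-\varepsilon e$, and define a function on the vertices of $\mathfrak G$ by $\psi(g,i)=\varepsilon^i\phi(g)$. Its Laplacian is $(\varepsilon a_q-q-1)\psi=0$. So the coboundary $d\psi$, viewed as a $1$-chain, is a cycle, that is, $d\psi\in\Xcal\otimes k$. It has eigenvalue $a_r$ for $T_r$ and eigenvalue $\varepsilon$ for $w$.

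We first construct a map $J[p]\to V_k$. In \eqref{toric}, the operator $w\Phi$ acts by $q=-1$ on the submodule and by $1$ on the quotient. As $p$ is odd, its eigenspaces split the sequence, compatibly with $\Phi$, $w$ and the $T_r$. Let $\beta\colon J[p]\to k$ be evaluation at $d\psi$ on the submodule and zero on its complement. Then
\[
\beta\circ T_r=a_r\beta,\qquad\beta\circ w=\varepsilon\beta,\qquad\beta\circ\Phi=-\varepsilon\beta.
\]
Let $W$ be the largest quotient of $J[p]\otimes k$ on which $T_r=a_r$ for all $r\notin S\cup\{q\}$. By (X1) and Chebotarev's theorem, each $g\in G_\Q$ satisfies on $W$ its characteristic polynomial on $V$. Since $V$ is absolutely irreducible, the theorem of Boston, Lenstra and Ribet \cite{BLR} shows that $W$ is a direct sum of copies of $V_k$.

Let $e^*\in V_k^*$ take the value $1$ on $e$ and vanish on the other eigenline of $\Phi$. The functional $\beta$ factors through $W$ and has the same $\Phi$-eigenvalue as $e^*$. Hence $\beta=e^*\circ\alpha$ for a unique $G_\Q$-equivariant map $\alpha\colon J[p]\to V_k$. By uniqueness, $\alpha\circ w=\varepsilon\alpha$. On $\Hom(\Xcal,\mu_p)$ we have $\Phi=-w$, so $\alpha$ maps this submodule into $ke$. Therefore
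\begin{equation}\label{alpha}
\alpha(u)=u(d\psi)\,e\qquad\text{for }u\in\Hom(\Xcal,\mu_p).
\end{equation}

By Lemma \ref{noneis}(1) and (X1), there is a prime $r\notin S\cup\{q\}$ with $a_r\ne r+1$ such that
\[
y=(T_r-r-1)\sum_{\sigma\in\Gcal_0}x_\sigma
\]
has degree zero on each geometric component. By (X3), $y$ is defined over some $K_n$. Let $\xi$ be the image under $\alpha$ of its Kummer class. By (X1), $\xi$ is unramified outside $S\cup\{q\}$. For $\gamma\in\Gamma$ write $\overline{\gamma y}=\partial b$. Then \eqref{kummer} and \eqref{alpha} give
\[
(\gamma\xi)(\sigma_q)=\pm(b,d\psi)\,e=\pm\psi(\overline{\gamma y})\,e=\pm(a_r-r-1)\,\Theta_\phi(\gamma)\,e.
\]
Dividing $\xi$ by the non-zero constant completes the proof.
\end{proof}

\section{Fine Selmer groups and toric periods}\label{selmer}
We first choose the auxiliary prime, in the manner of Kolyvagin.

\begin{lemma}\label{chebotarev}
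Let $c_0\in H^1(G_{K,S},V)$ be non-zero. There are a prime $q\notin S$ inert in $K$ and a Frobenius element $\Phi$ at $q$ which satisfy \textup{(A)} and $c_0(\Phi^2)\ne0$.
\end{lemma}
\begin{proof}
Let $M$ be the extension of $K$ cut out by $V$. We claim that $H^1(\Gal(M/K),V)=0$. This is clear if $p\nmid[M:K]$. Otherwise, Dickson's classification and (C2) show that $\Gal(M/K)$ contains the scalar $-1$, and the claim follows because $p$ is odd.

Thus $c_0$ restricts to a non-zero $G_K$-equivariant homomorphism $G_M\to V$, whose image spans $V$. Let $\tau$ be a complex conjugation. Suppose that
\[
c_0((\tau g)^2)=c_0(\tau g\tau)+c_0(g)
\]
vanishes for all $g\in G_M$. Replacing $g$ by $hgh^{-1}$ with $h\in G_K$ gives $\tau h\tau\,c_0(g)=h\,c_0(g)$. So $\tau$ commutes with $G_K$ on $V$ and is a scalar. This is impossible, since its eigenvalues are $1$ and $-1$.

Choose $g\in G_M$ with $c_0((\tau g)^2)\ne0$. By Chebotarev's theorem there is a Frobenius element $\Phi$ at an unramified prime $q\notin S$ which agrees with $\tau g$ on the Galois closure over $\Q$ of the field cut out by $c_0|_{G_M}$. It has the required properties.
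\end{proof}

\begin{theorem}\label{reciprocity}
Suppose that $R_S(K_\infty,V)$ is infinite. Then for every admissible pair $(D,U^p)$ there is an open subgroup of $\Gamma$ which fixes $\Theta_\phi$ for all $\phi\in\Acal_V(U^p)$.
\end{theorem}
\begin{proof}
Let $\gamma_0$ be a topological generator of $\Gamma$ and put $\vartheta=\gamma_0-1$. Let $\Omega=\F[[\Gamma]]=\F[[\vartheta]]$, with fraction field $\Kcal$. Consider the finitely generated $\Omega$-modules
\[
H=H^1(G_{K,S},V\otimes\Omega)=\varprojlim_nH^1(G_{K_n,S},V),\qquad H_{\rm loc}=\bigoplus_{v\mid S}H^1(K_v,V\otimes\Omega).
\]
Since $H^0(K,V)=0$, the module $H$ is free. Also $H/\vartheta H$ embeds in $H^1(G_{K,S},V)$.

By Shapiro's lemma, $R_S(K_\infty,V)$ is the kernel of
\[
H^1(G_{K,S},V\otimes\Kcal/\Omega)\to\bigoplus_{v\mid S}H^1(K_v,V\otimes\Kcal/\Omega).
\]
The source contains $H\otimes\Kcal/\Omega$ with finite index, and the target contains $H_{\rm loc}\otimes\Kcal/\Omega$. If $H\to H_{\rm loc}\otimes\Kcal$ were injective, $R_S(K_\infty,V)$ would therefore be finite. So the kernel of this map is a non-zero saturated submodule of $H$. We obtain $c=(c_n)\in H$ and $a\ge0$ such that $c_0\ne0$ and $\vartheta^ac$ is trivial at every place above $S$.

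Choose $q$ and $\Phi$ for $c_0$ as in Lemma \ref{chebotarev}. Choose an eigenvector $e$ of $\Phi$ with $\langle e,c_0(\Phi^2)\rangle\ne0$. The functions
\[
\nu_n(\gamma)=\langle e,(\gamma c_n)(\Phi^2)\rangle,\qquad\gamma\in\Gal(K_n/K),
\]
form an $\F$-valued measure $\nu$ on $\Gamma$. Its total mass is non-zero, so $\nu$ is a unit of $\Omega$. The measure attached in the same way to $\vartheta^ac$ is $\nu'=(\gamma_0^{-1}-1)^a\nu$.

Let $\phi\in\Acal_V(U^p)$, and take $\xi$ and $n$ from Proposition \ref{class}. For $\gamma'\in\Gamma$, the sum of the local Tate pairings of $\gamma'\xi$ and $\vartheta^ac_n$ over all places of $K_n$ is zero. The places above $S$ contribute nothing, because $\vartheta^ac_n$ is trivial there. At places outside $S\cup\{q\}$ both classes are unramified, so these contribute nothing either. Over $K_q$, the pairing of a class $u$ with an unramified class $u'$ is a fixed non-zero multiple of $\langle u(\sigma_q),u'(\Phi^2)\rangle$. As $q$ splits completely in $K_n/K$, we get
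\[
\int_\Gamma\Theta_\phi(\gamma\gamma')\,d\nu'(\gamma)=0\qquad\text{for all }\gamma'\in\Gamma.
\]
The measure $\nu'$ is a unit multiple of $\vartheta^a$, so $\vartheta^a\Theta_\phi=0$. If $p^b\ge a$, then $\gamma_0^{p^b}-1=\vartheta^{p^b}$ kills $\Theta_\phi$. The integer $b$ does not depend on $\phi$.
\end{proof}

\section{Non-vanishing modulo $p$ of toric periods}\label{periods}
\subsection{A choice of admissible pair}
By the theorem of Khare and Wintenberger \cite{KW}, $V$ arises from a newform $f$ whose level is divisible only by primes in $S\setminus\{p\}$. By (C2), its weight is $\equiv2\pmod{p-1}$ and its character has $p$-power order. Multiplying by the Hasse invariant and applying the Deligne--Serre lifting lemma if necessary, we may suppose that the weight is $2j$ with $j\equiv1\pmod{p-1}$. After a twist by a character of $p$-power order, we may also suppose that the character of $f$ is trivial.

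Let $\pi$ be the corresponding automorphic representation of $\mathrm{PGL}_2$. For $r\notin S$, the eigenvalue of $T_r$ on $\pi$ is $r^{1-j}a_r(f)$, which reduces to $a_r$.

Let $v\in S\setminus\{p\}$. If $v$ splits in $K$, then $\pi_v$ has a non-zero vector fixed by the maximal compact subgroup of $T(\Q_v)$, namely a translate of the new vector. Suppose that $v$ does not split. By the theorem of Tunnell and Saito \cite{Tun,Sai}, a non-zero $T(\Q_v)$-fixed vector exists either in $\pi_v$ or in its Jacquet--Langlands transfer to the division algebra, but not in both. Let $\Sigma$ be the set of $v$ for which the second alternative holds. Let $D$ be the definite quaternion algebra whose finite ramification set is
\[
\Sigma\ \text{ if $\#\Sigma$ is odd},\qquad\Sigma\cup\{p\}\ \text{ if $\#\Sigma$ is even}.
\]
By (C1), $K$ embeds in $D$ in both cases. We can then choose $U^p$ so that $(D,U^p)$ is admissible and the transfer of $\bigotimes_{v\ne p,\infty}\pi_v$ to $G(\A_f^p)$ has a non-zero $U^p$-fixed vector. We keep this pair for the rest of the section.

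\begin{proposition}\label{independence}
Let $t_1,\dots,t_m\in T(\A_f)$ be independent, and let $b_1,\dots,b_m\in k$ with $b_1\ne0$. There are $\phi\in\Acal_V(U^p)$ and $t\in T(\A_f)$ such that $\sum_ib_i\phi^\natural(tt_i)\ne0$.
\end{proposition}

We prove this by contradiction in the next two subsections. Since $\Acal_V(U^p)$ is stable under $G(\Q_p)$, its failure means that
\begin{equation}\label{relation}
\sum_{i=1}^mb_i\phi^\natural(tt_ig)=0\qquad\text{for all }\phi\in\Acal_V(U^p),\ t\in T(\A_f),\ g\in G(\Q_p).
\end{equation}

\subsection{The case where $D$ splits at $p$}
We use \cite[Corollary 2.10]{CV}. As $T(\Q_p)$ is compact, it reads as follows.

\begin{theorem}[Cornut--Vatsal]\label{CV}
Suppose that $D$ splits at $p$. Let $U\subset G(\A_f)$ be a compact open subgroup and let $t_1,\dots,t_m$ be independent. For every $g\in G(\Q_p)$ outside a compact subset, the following holds. Given $t_0\in T(\A_f)$ and $h_1,\dots,h_m\in D^1(\A_f)$, there is $t\in T(\A_f)$ such that
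\[
tt_ig\in G(\Q)\,t_0t_igh_i\,U\qquad(1\le i\le m).
\]
\end{theorem}

The Jacquet--Langlands transfer of $\pi$ to $G$ contains a non-zero form fixed by $U^p$. Its $p$-adic avatar is a continuous function on the compact space $G(\Q)\backslash G(\A_f)/U^p$, with values in a vector space over a finite extension of $\Q_p$. Take a non-zero coordinate, scale it to have supremum norm one, and reduce it. This gives a non-zero $\phi\in\Acal_V(U^p)$.

Apply Theorem \ref{CV} with a group $U$ fixing $\phi^\natural$ and with $(h_1,\dots,h_m)=(h,1,\dots,1)$. Subtracting the relations \eqref{relation} for $t$ and for $t_0$ gives
\[
\phi^\natural(t_0t_1gh)=\phi^\natural(t_0t_1g)
\]
for all $h\in D^1(\A_f)$, all $t_0\in T(\A_f)$, and all $g$ outside a compact set. Such $g$ represent every reduced norm class in $\Q_p^\times/(\Q_p^\times)^2$. By \eqref{onto}, $\phi^\natural$ is fixed by $D^1(\A_f)$. This contradicts Lemma \ref{noneis}(2) and (3).

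\subsection{The case where $D$ ramifies at $p$}
We use the objects of \S\ref{setup}: the tower $Y_\infty$ of curves over $k$ attached to the indefinite algebra with ramification set $\Sigma$, the maps $\iota_g\colon\Spec k[[x]]\to Y_\infty$, and the section $\mathbf h$. Write $\omega_Y$ for the sheaf of differentials.

By the Jacquet--Langlands correspondence, $\pi$ gives a non-zero $U^p$-invariant section of $\omega_Y^{\otimes j}$ on the tower in characteristic zero. Scale it so that it is integral with non-zero reduction. We obtain a non-zero $U^p$-invariant section $\eta$ of $\omega_Y^{\otimes j}$ on $Y_\infty$, with $T_r\eta=a_r\eta$ for $r\notin S$. Write
\[
\iota_g^*\eta=\sum_{n\ge0}\phi_n(g)\,x^n\,(dx)^j\qquad(g\in G(\A_f)).
\]
By (U1), each $\phi_n$ lies in $\Acal_V(U^p)$. By (U2), they are not all zero. The coefficients of $\eta^\natural=\prod_{v\in S'}(1+\varpi_v)\eta$ are the $\phi_n^\natural$. Consider
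\[
F=(\eta^\natural)^{p-1}/\mathbf h^{\,j},
\]
a rational function on a curve $Y$ of sufficiently small level in the tower.

\begin{lemma}\label{nonconstant}
The function $F$ is non-constant on some connected component of $Y$.
\end{lemma}
\begin{proof}
Suppose not, and let $r\notin S$ be a prime. The group $D^1(\Q_r)\simeq\mathrm{SL}_2(\Q_r)$ preserves each component of $Y_\infty$, and it fixes $F$ and $\mathbf h$. On a component where $\eta^\natural\ne0$, it therefore multiplies $\eta^\natural$ by a character with values in $\mu_{p-1}$. The group is perfect, so this character is trivial. Hence $D^1(\Q_r)$ fixes $\eta^\natural$ and every $\phi_n^\natural$. This contradicts Lemma \ref{noneis}(2) and (3).
\end{proof}

By (U2) and \eqref{onto}, we can choose $t\in T(\A_f)$ and $d\in G(\Q_p)$ so that $\iota_{tt_1d}$ maps to a component as in the lemma. Put $\iota_i=\iota_{tt_id}$. Applying \eqref{relation} to all the $\phi_n$ gives
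\[
\sum_ib_i\,\iota_i^*\eta^\natural=0 .
\]
By (U4), $\iota_i^*\mathbf h=h(x)(dx)^{p-1}$ for a non-zero power series $h$ which does not depend on $i$. Fix a $(p-1)$-st root $h_0$ of $h^j$ in an algebraic closure of $k((x))$, and write $\iota_i^*\eta^\natural=y_ih_0(dx)^j$. Then
\[
\sum_ib_iy_i=0,\qquad y_i^{p-1}=\iota_i^*F .
\]
Since $b_1\ne0$, the element $\iota_1^*F$ is algebraic over $k(\iota_2^*F,\dots,\iota_m^*F)$. On the other hand, the $tt_i$ are independent, so Theorem \ref{density} shows that $(\iota_1,\dots,\iota_m)$ is dominant onto a component of $Y^m$. As $F$ is non-constant on the first factor, $\iota_1^*F$ is transcendental over that field. This contradiction finishes the proof of Proposition \ref{independence}.

\subsection{Proof of the main theorem}

\begin{theorem}\label{nonvanishing}
For the pair $(D,U^p)$ chosen above, no open subgroup of $\Gamma$ fixes $\Theta_\phi$ for all $\phi\in\Acal_V(U^p)$.
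\end{theorem}
\begin{proof}
Let $\Gamma'\subset\Gamma$ be open, and take $t_1,\dots,t_m$ from Lemma \ref{sum}. The elements of $T(\Q_p)$ with image in $\Gamma'$ form an uncountable set, while $T(\Q)$ is countable. So there is such an element $s$ for which $t_1,\dots,t_m,st_1,\dots,st_m$ are independent. By Proposition \ref{independence}, for some $\phi$ and $t$ we have
\[
\Theta_\phi(t)-\Theta_\phi(ts)=\sum_i\phi^\natural(tt_i)-\sum_i\phi^\natural(tst_i)\ne0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Theorems \ref{reciprocity} and \ref{nonvanishing}.

For (2), call a $\Z_p$-extension $L/K$ \emph{good} if every prime $v\mid S$ of $K$ either is finitely decomposed in $L$ or satisfies $H^0(K_v,V)=0$. The prime above $p$ and the primes split in $K/\Q$ are finitely decomposed in $K_\infty$ \cite{Bri}. So $K_\infty$ is good by (C3). Each prime splits completely in at most one $\Z_p$-extension of $K$, so all but finitely many $L$ are good.

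Put $N(L)=H^2(G_{K,S},V\otimes\F[[\Gal(L/K)]])$. Poitou--Tate duality identifies the dual of $R_S(L,V)$ with the kernel of the map from $N(L)$ to the corresponding local groups. If $L$ is good, these local groups are finite by local duality. In that case $N(L)$ is finite if and only if $R_S(L,V)$ is. In particular $N(K_\infty)$ is finite.

Let $\widetilde K$ be the $\Z_p^2$-extension of $K$, and let $\gamma_L$ generate $\Gal(\widetilde K/L)$. Since $G_{K,S}$ has $p$-cohomological dimension at most two,
\[
N(L)=N(\widetilde K)/(\gamma_L-1)N(\widetilde K).
\]
The case $L=K_\infty$ shows that $N(\widetilde K)$ is killed by a non-zero element of the two-dimensional regular local ring $\F[[\Gal(\widetilde K/K)]]$. Only finitely many of the pairwise non-associate primes $\gamma_L-1$ divide this element. So $N(L)$ is finite for all but finitely many $L$.

Now let $L$ be good with $N(L)$ finite, and let $\lambda$ be a uniformizer of $\Ocal$. The map $H^1(G_{L,S},V)\to H^1(G_{L,S},A)[\lambda]$ is surjective. The kernel of $H^1(L_w,V)\to H^1(L_w,A)$ is $H^0(L_w,A)/\lambda$. This kernel is finite, and it is zero for all but finitely many $w\mid S$. Hence $R_S(L,A)[\lambda]$ is finite. By Nakayama's lemma, the dual of $R_S(L,A)$ is finitely generated over $\Z_p$.

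Finally, define $\Omega$ and $\Kcal$ for $L$ as in \S\ref{selmer}. The group $H^2(G_{L,S},V)=H^2(G_{K,S},V\otimes\Kcal/\Omega)$ is a quotient of $N(L)\otimes\Kcal=0$. It maps onto $H^2(G_{L,S},A)[\lambda]$, so $H^2(G_{L,S},A)=0$.
\end{proof}

Corollary \ref{elliptic} is the case where $\mathbf T$ is the Tate module of $E$ and $S$ consists of $p$ and the primes of bad reduction.

\appendix
\section{Toric orbits of formal curves}\label{appendix}
\subsection{Basic set-up}\label{setup}
Let $D\supset K$ be a definite quaternion algebra ramified at $p$. Let $B_0$ be the indefinite algebra obtained by changing its invariants at $p$ and $\infty$, so that $B_0\otimes\A_f^p\simeq D\otimes\A_f^p$. The Shimura curves for $B_0^\times/\Q^\times$ with maximal level at $p$ have smooth models over $\Z_p$. If $B_0=\mathrm M_2(\Q)$, we omit the cusps. Let $Y_\infty$ be the tower of their fibres over $k$, on which $G(\A_f^p)$ acts on the right. Let $Y$ be the member of a sufficiently small level $U'=\prod_{v\ne p}U'_v$.

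A finite \'etale cover of $Y$ parametrizes elliptic curves, or abelian surfaces with an action of a maximal order of $B_0$. In the second case, homomorphisms are required to respect this action, and we cut down $p$-divisible groups and Tate modules by a rank one idempotent. In both cases we then have a $p$-divisible group of height two and dimension one.

Fix a supersingular object $A_0$, with $\mathrm{End}(A_0)\otimes\Q=D$. Let $\mathbf X/k[[x]]$ be the universal deformation of its $p$-divisible group in characteristic $p$. The group $(\Ocal_D\otimes\Z_p)^\times/\Z_p^\times$ acts continuously on $k[[x]]$. The Serre--Tate theorem and the description of the supersingular isogeny class (\cite[\S11]{Car}, \cite[Theorem 6.30]{RZ}) provide morphisms $\iota_g\colon\Spec k[[x]]\to Y_\infty$, for $g\in G(\A_f)$, with the following properties.
\begin{enumerate}
\item[(U1)] Each $\iota_g$ identifies $k[[x]]$ with the completed local ring of $Y$ at a supersingular point. For $\delta\in G(\Q)$, $h\in G(\A_f^p)$ and $u\in(\Ocal_D\otimes\Z_p)^\times$,
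\[
\iota_{\delta g}=\iota_g,\qquad\iota_{gh}=\iota_g\cdot h,\qquad\iota_{gu}=\iota_g\circ u .
\]
\item[(U2)] The components of $Y_\infty$ are indexed by $\Q_{>0}\backslash\A_f^\times/(\A_f^\times)^2\Z_p^\times$, and $\iota_g$ maps to the component of index $\Nrd g$.
\item[(U3)] Lift $g$ to $(D\otimes\A_f)^\times$. Then $\iota_g$ comes from an abelian scheme $A_g/k[[x]]$ with $p$-divisible group $\mathbf X$. There is a quasi-isogeny from its closed fibre to $A_0$ which induces $g_p$ on $p$-divisible groups.
\end{enumerate}
The Kodaira--Spencer map identifies the sheaf of differentials $\omega_Y$ with the tensor product of the Hodge bundles of the $p$-divisible group and of its dual. The product of their Hasse invariants is thus a section $\mathbf h$ of $\omega_Y^{\otimes(p-1)}$. It depends only on the $p$-divisible group, so we also have:
\begin{enumerate}
\item[(U4)] The section $\mathbf h$ is fixed by $G(\A_f^p)$, and $\iota_g^*\mathbf h$ is non-zero and independent of $g$.
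\end{enumerate}

\subsection{Isogenies and monodromy}
Fix independent $t_1,\dots,t_m\in T(\A_f)$ and $d\in G(\Q_p)$. Put $\iota_i=\iota_{t_id}$ and $A_i=A_{t_id}$.

\begin{lemma}\label{isogeny}
If $i\ne j$, then $A_i$ and $A_j$ are not isogenous over an algebraic closure of $k((x))$.
\end{lemma}
\begin{proof}
An isogeny is defined over a finite extension $k((s))$ and extends over $k[[s]]$. By (U3) it induces an endomorphism of $\mathbf X_{k[[s]]}$. For an element of $\Ocal_D\otimes\Z_p$ outside $\Z_p$, the locus in the deformation space where it lifts is defined by a non-zero ideal of $k[[x]]$ \cite{Kea}. Since $k[[x]]\to k[[s]]$ is injective, our endomorphism lies in $\Z_p$.

On the closed fibres, the isogeny gives an element $\delta\in D^\times$. By (U3), the image of $\delta$ in $G(\Q_p)$ is $(t_jd)_p(t_id)_p^{-1}=(t_j/t_i)_p$. Then $\delta\in D^\times\cap K_p^\times=K^\times$, contrary to independence.
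\end{proof}

Choose a prime $\ell\ne p$ which splits in $K$ and in $D$. Let $\widetilde Y\to Y$ be the tower obtained by shrinking the level at $\ell$. It is pro-\'etale with group $U'_\ell$. Let $Z\subset Y^m$ and $\widetilde Z\subset\widetilde Y^m$ be the Zariski closures of the image of $(\iota_1,\dots,\iota_m)$. Both are irreducible, and $\widetilde Z$ maps onto $Z$. Let $\mathbf M$ be the stabilizer of $\widetilde Z$ in $(U'_\ell)^m$. It is the decomposition group of the generic point, that is, the image of the absolute Galois group of $k(Z)$.

\begin{lemma}\label{monodromy}
The group $\mathbf M$ is open in $G(\Q_\ell)^m$.
\end{lemma}
\begin{proof}
Each $\iota_i$ is dominant onto a component of $Y$, and the $\ell$-adic monodromy of that component is open in $G(\Q_\ell)$. So the Lie algebra of $\mathbf M$ is a subalgebra of $\mathfrak{sl}_2(\Q_\ell)^m$ which maps onto each factor. If it is proper, Goursat's lemma gives $i\ne j$ such that its projection to the factors $i$ and $j$ is the graph of an automorphism of $\mathfrak{sl}_2(\Q_\ell)$. Such an automorphism is conjugation by an element of $\mathrm{GL}_2(\Q_\ell)$.

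The generic fibres of $A_i$ and $A_j$ descend to a finite extension of $k(Z)$. After a further finite extension, their two-dimensional rational Tate modules $W_i$ and $W_j$ are therefore isomorphic and absolutely irreducible. Descend everything to a field finitely generated over $\F_p$. The Galois group of this field acts by a character on the line of geometrically equivariant maps $W_i\to W_j$. Both determinants are cyclotomic, so the square of this character is trivial.

Hence $W_i\simeq W_j$ as Galois modules over a finitely generated field. By Zarhin's proof of Tate's isogeny conjecture over such fields \cite{Zar}, $A_i$ and $A_j$ are geometrically isogenous. This contradicts Lemma \ref{isogeny}.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{density}
Let $t_1,\dots,t_m\in T(\A_f)$ be independent and let $d\in G(\Q_p)$. Then the image of
\[
(\iota_{t_1d},\dots,\iota_{t_md})\colon\Spec k[[x]]\to Y^m
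\]
is Zariski dense in a connected component of $Y^m$.
\end{theorem}
\begin{proof}
Take a generator of a principal power of a prime of $K$ above $\ell$, and let $\delta\in T(\Q)$ be the image of a sufficiently divisible power of it. Then $\delta_v\in U'_v$ for $v\ne\ell,p$, the element $\delta_p$ is a unit, and $\delta_\ell$ generates an unbounded subgroup of the split torus $T(\Q_\ell)$. Since $\delta$ commutes with $t_i$, property (U1) gives
\[
\iota_i\cdot\delta^p=\iota_{\delta^{-1}t_id\,\delta^p}=\iota_{t_i\delta_p^{-1}d}=\iota_i\circ(d^{-1}\delta_p^{-1}d),
\]
where $\delta^p$ is the image of $\delta$ in $G(\A_f^p)$. The automorphism $d^{-1}\delta_p^{-1}d$ of $k[[x]]$ does not depend on $i$. Therefore $(\delta_\ell,\dots,\delta_\ell)$ preserves $\widetilde Z$.

By Lemma \ref{monodromy}, the stabilizer of $\widetilde Z$ in $G(\Q_\ell)^m$ contains a neighbourhood of the identity in each of the two root groups of $T(\Q_\ell)$ in each factor. Conjugating by powers of $(\delta_\ell,\dots,\delta_\ell)$ shows that it contains all these root groups. So it contains the image of $\mathrm{SL}_2(\Q_\ell)^m$.

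Each projection of $Z$ is dominant onto a component, so $\widetilde Z$ has a $k$-point whose coordinates are all ordinary. The $\mathrm{SL}_2(\Q_\ell)$-orbit of an ordinary point has infinite image in $Y$, because the endomorphism rings along it have unbounded conductor. Thus $Z(k)$ contains a product of $m$ infinite subsets of $Y(k)$, and $\dim Z=m$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ber} M. Bertolini, \emph{Iwasawa theory for elliptic curves over imaginary quadratic fields}, J. Th\'eor. Nombres Bordeaux \textbf{13} (2001).
\bibitem{BD98} M. Bertolini and H. Darmon, \emph{Heegner points, $p$-adic $L$-functions, and the Cerednik--Drinfeld uniformization}, Invent. Math. \textbf{131} (1998).
\bibitem{BD05} M. Bertolini and H. Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. \textbf{162} (2005).
\bibitem{BLR} N. Boston, H. Lenstra and K. Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris \textbf{312} (1991).
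\bibitem{BC} J.-F. Boutot and H. Carayol, \emph{Uniformisation $p$-adique des courbes de Shimura: les th\'eor\`emes de \v Cerednik et de Drinfeld}, Ast\'erisque \textbf{196--197} (1991).
\bibitem{Bri} D. Brink, \emph{Prime decomposition in the anti-cyclotomic extension}, Math. Comp. \textbf{76} (2007).
\bibitem{Bur} A. Burungale, \emph{On the non-triviality of the $p$-adic Abel--Jacobi image of generalised Heegner cycles modulo $p$, II: Shimura curves}, J. Inst. Math. Jussieu \textbf{16} (2017).
\bibitem{BBL} A. Burungale, K. B\"uy\"ukboduk and A. Lei, \emph{Anticyclotomic Iwasawa theory of abelian varieties of $\mathrm{GL}_2$-type at non-ordinary primes}, Adv. Math. \textbf{439} (2024).
\bibitem{Car} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986).
\bibitem{Chai} C.-L. Chai, \emph{Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli}, Invent. Math. \textbf{121} (1995).
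\bibitem{CS} J. Coates and R. Sujatha, \emph{Fine Selmer groups of elliptic curves over $p$-adic Lie extensions}, Math. Ann. \textbf{331} (2005).
\bibitem{CV} C. Cornut and V. Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. \textbf{10} (2005).
\bibitem{FW} B. Ferrero and L. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. \textbf{109} (1979).
\bibitem{GZ} H. Geng and S. Zhai, \emph{On Greenberg's conjecture for elliptic curves}, arXiv:2612.29268.
\bibitem{SGA} A. Grothendieck, \emph{Mod\`eles de N\'eron et monodromie}, SGA 7 I, Expos\'e IX, Lecture Notes in Math. \textbf{288} (1972).
\bibitem{HY} W. He and X. Yan, \emph{Cusp distribution and $\ell$-divisibility of cyclotomic $L$-values}, arXiv:2612.21606.
\bibitem{Hida} H. Hida, \emph{The Iwasawa $\mu$-invariant of $p$-adic Hecke $L$-functions}, Ann. of Math. \textbf{172} (2010).
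\bibitem{Hsi} M.-L. Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$-functions}, Doc. Math. \textbf{19} (2014).
\bibitem{Kea} K. Keating, \emph{Lifting endomorphisms of formal $A$-modules}, Compositio Math. \textbf{67} (1988).
\bibitem{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture I, II}, Invent. Math. \textbf{178} (2009).
\bibitem{Mat} A. Matar, \emph{Fine Selmer groups, Heegner points and anticyclotomic $\Z_p$-extensions}, Int. J. Number Theory \textbf{14} (2018).
\bibitem{PW} R. Pollack and T. Weston, \emph{On anticyclotomic $\mu$-invariants of modular forms}, Compos. Math. \textbf{147} (2011).
\bibitem{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. \textbf{141} (1996).
\bibitem{Rat} M. Ratner, \emph{Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups}, Duke Math. J. \textbf{77} (1995).
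\bibitem{Rib} K. Ribet, \emph{On modular representations of $\Gal(\overline\Q/\Q)$ arising from modular forms}, Invent. Math. \textbf{100} (1990).
\bibitem{Sai} H. Saito, \emph{On Tunnell's formula for characters of $\mathrm{GL}(2)$}, Compositio Math. \textbf{85} (1993).
\bibitem{Ser} J.-P. Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. \textbf{95} (1996).
\bibitem{Tun} J. Tunnell, \emph{Local $\epsilon$-factors and characters of $\mathrm{GL}(2)$}, Amer. J. Math. \textbf{105} (1983).
\bibitem{Vat} V. Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke Math. J. \textbf{116} (2003).
\bibitem{Zar} Yu. Zarhin, \emph{Abelian varieties over fields of finite characteristic}, Cent. Eur. J. Math. \textbf{12} (2014).
\end{thebibliography}
\end{document}
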